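\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{thm*}{Theorem}
\newtheorem*{mainthm}{Theorem \ref{main}}
\newtheorem*{maincor}{Corollary \ref{consequences}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{qn*}{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Col}{Col}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\sub}{\subseteq}
\newcommand{\up}{{\uparrow}}
\newcommand{\Fr}{Fra\"{i}ss\'{e} }

\title{Minimal flows of the generic nested tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

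\begin{abstract}
Tsankov asked whether the automorphism groups of certain sparse graphs have a non-trivial minimal flow with a comeagre orbit. We show that an oligomorphic group which is not extremely amenable need not have any such flow. We construct a structure $M$, homogeneous in a finite relational language, and a non-trivial metrisable minimal flow $X$ of $\Aut(M)$ such that every non-trivial minimal flow factors to $X$ on a comeagre set and has all orbits meagre. The structure $M$ is finitely bounded and NIP.
\end{abstract}

\maketitle

\section{Introduction}

The Kechris--Pestov--Todor\v{c}evi\'{c} correspondence \cite{KPT05}, as developed in \cite{NVT13}, \cite{Zuc16}, \cite{BMT17}, describes the minimal flows of the automorphism group of any structure with an $\omega$-categorical Ramsey expansion. We take this theory as known, and record the part which motivates the present paper.

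\begin{thm*}[{\cite[Theorems 1.1, 1.2]{BMT17}, \cite[Proposition 14.1]{AKL14}}]
A Polish group $G$ has metrisable universal minimal flow iff it has a coprecompact extremely amenable closed subgroup. In this case every minimal $G$-flow has a comeagre orbit.
\end{thm*}

Evans, Hubi\v{c}ka and Ne\v{s}et\v{r}il \cite{EHN19} showed that these properties can fail for an $\omega$-categorical structure. They studied two sparse graphs $M_0$, $M_F$ given by Hrushovski constructions, of which $M_F$ is $\omega$-categorical. Sullivan \cite{Sul25} studied a simpler variant $M_1$.

\begin{thm*}[{\cite[Theorem 5.2]{EHN19}, \cite[Theorem 4.1]{Sul25}}]
Every minimal subflow of the flow of orientations of $M_0$ or $M_F$ has all orbits meagre. The same holds for every minimal subflow of the flow of linear orders on $M_1$.
\end{thm*}

Brenner, Hubi\v{c}ka, Jahel and Ne\v{s}et\v{r}il \cite{BHJN26} recently found another oligomorphic group with a minimal flow of this kind, using Boolean algebras with a parity map. Each of these results concerns particular flows. The following question concerns all of them at once (see the concluding remarks of \cite{EHN19}, and \cite{Sul25}).

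\begin{qn*}[Tsankov]
Do the automorphism groups of these sparse graphs have a non-trivial metrisable minimal flow with a comeagre orbit?
\end{qn*}

Behind this lies a general problem. If an oligomorphic group has non-trivial minimal flows, must at least one of them have a comeagre orbit? A positive answer would mean that some part of the first theorem survives for every $\omega$-categorical structure. (The restriction to oligomorphic groups matters: the discrete group $\mathbb{Q}$ has no such flow.) Our main result is that the answer is negative, even in a finite relational language.

\begin{mainthm}
There are a countable structure $M$, homogeneous in a finite relational language, finitely bounded and NIP, and a non-trivial metrisable minimal flow $X$ of $G=\Aut(M)$, such that for every non-trivial minimal $G$-flow $Y$:
\begin{enumerate}
\item there is a continuous equivariant map from an invariant dense $G_\delta$ subset of $Y$ to $X$;
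\item for each $a\in M$, all orbits of the stabiliser $G_a$ on $Y$ are nowhere dense. In particular, all $G$-orbits on $Y$ are meagre.
\end{enumerate}
\end{mainthm}

We do not assume that $Y$ is metrisable. Part (1) says that, up to meagre sets, $X$ is the least non-trivial minimal flow of $G$.

Recall from \cite{Zuc21} that $\Gamma\leq G$ is \emph{presyndetic} if for each open subgroup $V$ there is a finite set $F$ with $FV\Gamma=G$.

\begin{maincor}
For $M$ and $G$ as above:
\begin{enumerate}
\item $G$ has no proper closed presyndetic subgroup;
\item no non-trivial minimal $G$-flow has an invariant probability measure;
\item no two non-trivial minimal $G$-flows are disjoint;
\item every extremely amenable subgroup of $G$ has infinitely many orbits on $M^2$.
\end{enumerate}
\end{maincor}

In combinatorial terms, (1) says that no proper homogeneous relational expansion of $M$ has the expansion property, whether or not it is Ramsey and whether or not it is precompact. By (4), $M$ has no $\omega$-categorical Ramsey expansion. As a by-product, the question of Bodirsky, Pinsker and Tsankov \cite{BPT13} on Ramsey expansions in finite relational languages, listed as open in \cite{BHJN26}, has a negative answer within the NIP structures.

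The structure $M$ is a dense tree in which the cones at each node themselves form a tree. Structures of this general shape were built by Bhattacharjee and Macpherson \cite{BM06} (see also \cite{ABM24}), and labelling the branches at each point of a tree is an idea from the kaleidoscopic groups of \cite{DMW19}. The new feature is that the labels are points higher up in the structure. Our Ramsey theorem is proved by an induction on trees, in the tradition of \cite{Sok15}, \cite{Kwi18}, \cite{BT23}.

The strategy of Section \ref{flows} comes from \cite{Sul25}: take a point fixed by an extremely amenable group, and use finite pieces of it to force an orientation. In \cite{Sul25} the finite pieces are constructed explicitly for linear orders. We show that for $M$ they exist in every non-trivial minimal flow.

We do not decide Tsankov's question for $M_0$, $M_1$ or $M_F$ themselves, and we do not identify the universal minimal flow of $G$.

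\section{Background}

We collect some standard material. Flows are non-empty, compact and Hausdorff, and a flow is \emph{non-trivial} if it has more than one point.

\subsection{Ramsey classes}\label{ramseybackground}

Languages may contain function and constant symbols, and substructures are closed under these. A class of finite structures has the \emph{Ramsey property} if for all $A,B$ in the class there is $C$ in the class such that every $2$-colouring of $\Emb(A,C)$ is constant on $g\circ\Emb(A,B)$ for some $g\in\Emb(B,C)$.

Iteration gives the same statement for any finite number of colours. It also gives the usual \emph{product Ramsey property}: given finitely many pairs $(A_k,B_k)$, each from a class in which the above holds for $A_k$, there are $C_k$ such that every $2$-colouring of $\prod_k\Emb(A_k,C_k)$ is constant on some set $\prod_k g_k\circ\Emb(A_k,B_k)$. Both remarks apply to any class of embeddings closed under composition.

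\begin{fact}[{\cite[Theorem 4.8]{KPT05}; see \cite[Theorems 2.11, 2.13]{EHN19}}]\label{kpt}
A hereditary class of finite structures in a finite language with the joint embedding and Ramsey properties has the amalgamation property, and the automorphism group of its \Fr limit is extremely amenable.
\end{fact}

\subsection{Generic factors}

Let $Y$ be a minimal $G$-flow and $Z$ a $G$-flow. We call $Z$ a \emph{generic factor} of $Y$ if there are an invariant dense $G_\delta$ set $Y_0\sub Y$ and a continuous equivariant map $\pi:Y_0\to Z$ with dense image.

\begin{lem}\label{generic}
In this situation $Z$ is minimal, and $\pi(W\cap Y_0)$ is somewhere dense for every non-empty open $W\sub Y$. Every generic factor of $Z$ is a generic factor of $Y$.
\end{lem}
\begin{proof}
Finitely many translates of $W$ cover $Y$, so finitely many translates of $\overline{\pi(W\cap Y_0)}$ cover $Z$. Hence this closed set has non-empty interior. Every non-empty open subset of $Z$ contains a closed set of this form, so $Z$ is minimal.

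It also follows that preimages under $\pi$ of closed nowhere dense sets are nowhere dense. So the preimage of a dense $G_\delta$ set is a dense $G_\delta$ set, which gives the last statement.
\end{proof}

\subsection{Flows of colourings}

Let $M$ be the \Fr limit of a class of finite structures, and let $G=\Aut(M)$. For a finite substructure $A$, let $\Col(A)$ be the flow $\{0,1\}^{\Emb(A,M)}$, with action $(gy)(f)=y(g^{-1}f)$.

\begin{lem}\label{subshift}
Every non-trivial minimal $G$-flow $Y$ has a generic factor which is a non-trivial minimal subflow of some $\Col(A)$.
\end{lem}
\begin{proof}
By continuity of the action, there are a finite substructure $A$ and a non-empty open set $U\sub Y$ which is not dense and is invariant under the pointwise stabiliser of $A$. For $f\in\Emb(A,M)$ put $U_f=gU$, where $g\in G$ extends $f$. Let $Y_0$ be the complement of the union of the boundaries of the countably many sets $U_f$.

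For $y\in Y_0$ put $\pi(y)(f)=1$ iff $y\in U_f$. Then $\pi$ is continuous, equivariant and non-constant. The closure of its image is minimal by Lemma \ref{generic}.
\end{proof}

\section{Nested trees}

\subsection{The class \texorpdfstring{$\C$}{C}}

\begin{defn}
A \emph{nested tree} is a finite non-empty set with the following data.
\begin{enumerate}
\item A strict partial order $<$ with a greatest element, the \emph{top}, such that each set $\up x=\{z:z>x\}$ is a chain. We write $x\sim y$, and call $x,y$ \emph{siblings}, if $\up x=\up y$. The $\sim$-classes are called \emph{cells}.
\item On each cell, a tree in the sense of graph theory.
\item For each point $x$, an injective map from the set of edges at $x$ to $\up x$. We call the image of an edge its \emph{label at $x$}.
\item A partition of the points into black and white points.
\end{enumerate}
\end{defn}

So each edge has two labels, one at each end. We regard nested trees as structures in the language $L$ consisting of $<$, $\sim$, a predicate for the black points, and the following functions.
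\begin{itemize}
\item For distinct siblings $x,y$, the point $e(x,y)$ is the label at $x$ of the first edge on the path from $x$ to $y$.
\item For siblings $x,y,z$, the point $m(x,y,z)$ is their median in the tree on their cell.
\item If $x,y$ are comparable, $j(x,y)$ is the larger. Otherwise there is a unique pair of distinct siblings $x'\geq x$, $y'\geq y$, and $j(x,y)=x'$.
\end{itemize}
In all other cases $e$ and $m$ return their first argument. Let $\C$ be the class of nested trees, viewed as $L$-structures.

\begin{lem}\label{axioms}
$\C$ is the class of finite non-empty models of a finite set of universal sentences in four variables. In particular, $\C$ is hereditary.
\end{lem}
\begin{proof}
We take the conventions on default values together with the following axioms, all true in nested trees.
\begin{enumerate}[label=(\roman*)]
\item $<$ is a strict partial order, each $\up x$ is a chain, $\sim$ is an equivalence relation, and $x\sim y$ implies $\up x=\up y$. If $x,y$ are comparable then $j(x,y)$ is the larger. If not, then $j(x,y)\geq x$ and $j(y,x)\geq y$ are distinct and $\sim$-related.
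\item Each $\sim$-class is closed under $m$. For each $r$ in the class, the relation $x\sqsubseteq y$ given by $m(r,x,y)=x$ is a partial order on the class with least element $r$, in which the predecessors of each element form a chain. In this order $m(r,x,y)$ is the meet of $x,y$, and $m(x,y,z)$ is the largest of the pairwise meets of $x,y,z$.
\item If $x\sim y\sim z$ and $x\notin\{y,z\}$, then $e(x,y)>x$, and $e(x,y)\neq e(x,z)$ iff $m(x,y,z)=x$.
\end{enumerate}
Consider a finite model. Two distinct maximal points $x,y$ would satisfy $x\sim y$ by (i), contradicting $e(x,y)>x$. So there is a top.

Suppose $x\neq y$ and $\up x=\up y$. If $j(x,y)>x$, then $j(x,y)$ and $j(y,x)$ are both $\geq y$ and so are comparable, which is impossible for distinct $\sim$-related points. Thus $j(x,y)=x$, and likewise $j(y,x)=y$, so $x\sim y$. Hence $\sim$ and $j$ have their intended meanings.

By (ii), each cell carries a tree with median $m$. By (iii), $e$ comes from a labelling of its edges.
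\end{proof}

\subsection{Generated substructures}

Let $\tau$ be the term $e(m(j,j,j),m(j,j,j))$, written in twelve distinct variables. Note that $\tau(x,\dots,x)=x$.

\begin{lem}\label{closure}
Let $S$ be a non-empty subset of a nested tree. The substructure generated by $S$ is $\tau(S^{12})$, and it has at most $18|S|$ points.
\end{lem}
\begin{proof}
Put $S_1=j(S^2)$, $S_2=m(S_1^3)$ and $S_3=e(S_2^2)=\tau(S^{12})$, so that $S\sub S_1\sub S_2\sub S_3$. Let $S^{\uparrow}$ be the upward closure of $S$, and call a cell \emph{active} if it contains at least two points of $S^\uparrow$.

The set $S_1$ consists of $S$ and the points of $S^\uparrow$ in active cells. The set $S_2$ is obtained from $S_1$ by adding, in each active cell, the branch points of the subtree spanned by $S_1$. So $S_2$ is closed under $m$. The points of $S_3\setminus S_2$ lie in $S^\uparrow$, and hence not in active cells. Thus $S_3$ agrees with $S_2$ on active cells and has at most one point in any other cell. So $S_3$ is closed under $m$ and $e$.

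Every point of $S_3$ lies in $S^\uparrow$ or in an active cell, and every point strictly above a point of $S_3$ lies in $S^\uparrow$. So if $u,v\in S_3$ are incomparable, the cell of $j(u,v)$ and $j(v,u)$ is active, and $j(u,v)$ is either $u$ or a point of $S_1$. Hence $S_3$ is closed under $j$.

Finally, $S^\uparrow$ has at most $|S|$ minimal points, so the sum of $|D\cap S^\uparrow|-1$ over the active cells $D$ is less than $|S|$. This gives $|S_1|\leq3|S|$. Adding branch points at most doubles the size, and a tree on $k$ points has $2(k-1)$ labels. So $|S_3|\leq3|S_2|\leq6|S_1|\leq18|S|$.
\end{proof}

\section{Rootings: a Ramsey expansion of \texorpdfstring{$\C$}{C}}

\subsection{Rooted nested trees}

\begin{defn}\label{rooting}
Let $P$ be a nested tree with white top. A \emph{rooting} of $P$ is a map $s:P\to P$ fixing the top, such that every other cell has a point $r$, its \emph{root}, with:
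\begin{itemize}
\item $s(x)=e(x,r)$ for each $x\neq r$ in the cell;
\item $s(r)>r$, and $s(r)$ is not the label at $r$ of any edge.
\end{itemize}
\end{defn}

The root of a cell is unique. Two distinct siblings cannot each separate the other from the root, so
\begin{equation}\label{clause}
s(x)=e(x,y)\quad\text{or}\quad s(y)=e(y,x)\qquad\text{for all distinct siblings }x,y.
\end{equation}
Put $x\wedge y=m(x,y,r)$ if $x,y$ lie in a cell with root $r$, and $x\wedge y=x$ otherwise. Let $L^+$ consist of $L$, $s$, $\wedge$ and a constant for the top. Let $\D$ be the class of rooted nested trees, viewed as $L^+$-structures.

\begin{lem}\label{rootedsub}
Let $P\in\D$, and let $B$ be an $L$-substructure which contains the top and is closed under $s$. Then $B$ is closed under $\wedge$ iff $s|_B$ is a rooting of $B$, and in this case $B$ and $P$ induce the same $\wedge$ on $B$. So $\D$ is hereditary, and its embeddings are the $L$-embeddings preserving $s$ and the top.
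\end{lem}
\begin{proof}
Let $D$ be a cell of $P$, other than that of the top, which meets $B$. Let $r$ be its root. A point $r'\in B\cap D$ is a root for $B\cap D$ iff it lies on the path from $x$ to $r$ for every $x\in B\cap D$. If $B\cap D$ is closed under $\wedge$, then the meet of all its points is such a point. Conversely, given such a point $r'$, we have $m(x,y,r)=m(x,y,r')$ for $x,y\in B\cap D$.
\end{proof}

Given $B\in\C$ and a chosen point in each cell, we define $B^+\in\D$ as follows: add a new white top, make the chosen points roots, and let $s$ send each of them to the new top. An embedding $A\to B$ taking chosen points to chosen points extends to an embedding $A^+\to B^+$.

\subsection{The Ramsey property}

Labels point upwards, so in an induction on trees we must allow labels outside the tree.

Let $\Lambda$ be a finite non-empty chain. A \emph{$\Lambda$-tree} is a finite, possibly empty, set $T$ with a nested tree structure on $T\cup\Lambda$ in which $\Lambda$ lies above all of $T$, together with a map $s$ on $T$ satisfying Definition \ref{rooting} on each cell in $T$. We ignore whether the points of $\Lambda$ are black or white. An \emph{embedding} $T\to U$ of $\Lambda$-trees is an $L$-embedding $T\cup\Lambda\to U\cup\Lambda$ which fixes $\Lambda$ pointwise and preserves $s$. A $\Lambda$-tree is also a $\Lambda'$-tree for any chain $\Lambda'\supseteq\Lambda$, with the same embeddings.

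The maximal points of a non-empty $\Lambda$-tree $T$ form a cell, the \emph{first cell}, whose root is the \emph{head} of $T$. An embedding is \emph{level} if it maps the first cell into the first cell. (The empty embedding counts as level.) For $y$ in the first cell, the points below $y$ form a $(\Lambda\cup\{y\})$-tree $T^y$.

Let $x$ be the head of $T$ and let $\lambda\in\Lambda\setminus\{s(x)\}$. The siblings $y\neq x$ of $x$ with $e(x,y)=\lambda$, together with the points below them, form a $\Lambda$-tree $T_\lambda$. We call the $T_\lambda$ and $T^x$ the \emph{components} of $T$. They can be prescribed freely: to assemble $T$, join $x$ to the head $y$ of each non-empty $T_\lambda$ by an edge with label $\lambda$ at $x$ and label $s(y)$ at $y$.

Say that two heads \emph{agree} if they are both black or both white and have the same value of $s$. For non-empty $\Lambda$-trees $T,U$ with heads $x,y$, the definitions give the following.
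\begin{enumerate}[label=(\alph*)]
\item There is no embedding taking $x$ to $y$ unless the heads agree. If they do, such embeddings correspond exactly to choices of level embeddings $T_\lambda\to U_\lambda$ for all $\lambda$ and of an embedding $T^x\to U^y$ (identifying $x$ with $y$).
\item The other level embeddings $T\to U$ are exactly the level embeddings of $T$ into one of the $U_\lambda$.
\item The embeddings $T\to U$ which are not level are exactly the embeddings of $T$ into one of the $U^v$, for $v$ in the first cell of $U$.
\item $T$ and $U$ embed in a common $\Lambda$-tree: place $U$ below a minimal point of $T$. If $|\Lambda|\geq2$, the embeddings can be taken level: attach $U$ as a new branch at a point of the first cell of $T$ furthest from the head.
\end{enumerate}

\begin{prop}\label{ramsey}
Let $A,B_0,B_1$ be $\Lambda$-trees, with $A$ non-empty.
\begin{enumerate}
\item There is a $\Lambda$-tree $C$ such that, for every $\{0,1\}$-colouring of the level embeddings $A\to C$, there are $i\in\{0,1\}$ and a level embedding $g:B_i\to C$ such that $gf$ has colour $i$ for every level embedding $f:A\to B_i$.
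\item The same holds with the word ``level'' omitted throughout.
\end{enumerate}
\end{prop}
\begin{proof}
We call $C$ a \emph{witness} for $B_0$ in colour $0$ and $B_1$ in colour $1$. We use induction on $|A|$, for all $\Lambda$ simultaneously, proving first (1) and then (2). Each part is proved by an inner induction on $|B_0|+|B_1|$, again for all $\Lambda$. If some $B_i$ is empty we take $C$ empty, so assume that neither is.

(1) For $i=0,1$, form $B_i'$ from $B_i$ by replacing each component $(B_i)_\lambda$ with a witness, in the sense of (1), for $(B_i)_\lambda$ in colour $i$ and $B_{1-i}$ in colour $1-i$.

Suppose that the level embeddings $A\to B'_i$ are coloured, and that all those taking head to head have colour $i$. We claim that the conclusion of (1) then holds in $B_i'$. If some $(B_i')_\lambda$ contains a level copy of $B_{1-i}$ in colour $1-i$, we are done by (b). Otherwise each $(B'_i)_\lambda$ contains a level copy of $(B_i)_\lambda$ in colour $i$. By (a), these copies assemble to an embedding $B_i\to B_i'$ taking head to head. By (b), this embedding is as required.

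If the head of some $B_i$ does not agree with that of $A$, the claim shows that $C=B'_i$ works. So suppose that all three heads agree. Applying (d) to each component, we find a $\Lambda$-tree $J$ into which $B_0'$ and $B_1'$ embed head to head. (If $|\Lambda|=1$, there are no components $T_\lambda$.)

The components of $A$ are smaller than $A$. So the induction hypothesis, (a) and the product Ramsey property give a $\Lambda$-tree $C$ with the following property. For each colouring, there is a head-to-head copy of $J$ in $C$ on which all head-to-head embeddings of $A$ have one colour $i$. Now apply the claim to the copy of $B_i'$ in this copy of $J$.

(2) For $i=0,1$, form $B_i'$ from $B_i$ as follows. For each $y$ in the first cell, replace $B_i^y$ with a witness, in the sense of (2), for $B_i^y$ in colour $i$ and $B_{1-i}$ in colour $1-i$. Here $A$ and $B_{1-i}$ are regarded as $(\Lambda\cup\{y\})$-trees. Let $C$ be a witness for $B_0',B_1'$ in the sense of (1).

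Given a colouring of the embeddings $A\to C$, take a level copy of some $B_i'$ on which all level embeddings of $A$ have colour $i$. If some $(B'_i)^y$ contains a copy of $B_{1-i}$ in colour $1-i$, we are done. Otherwise each $(B_i')^y$ contains a copy of $B_i^y$ in colour $i$. These copies and the first cell form a copy of $B_i$, which is as required by (c).
\end{proof}

\subsection{The \Fr limits}

\begin{cor}\label{fraisse}
$\C$ and $\D$ are \Fr classes, and the automorphism group of the \Fr limit of $\D$ is extremely amenable.
\end{cor}
\begin{proof}
By Lemma \ref{rootedsub}, $\D$ is the class of $\Lambda$-trees where $\Lambda$ is a single point. So $\D$ has the joint embedding property by (d) and the Ramsey property by Proposition \ref{ramsey}(2), and Fact \ref{kpt} applies.

Given embeddings $A\to B_1$, $A\to B_2$ in $\C$, choose a point in each cell of $A$ and extend this choice to $B_1$ and $B_2$. The $L$-reduct of an amalgam of $B_1^+,B_2^+$ over $A^+$ is an amalgam in $\C$. Joint embedding follows in the same way.
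\end{proof}

From now on, $M$ and $N$ denote the \Fr limits of $\C$ and $\D$, and we put $G=\Aut(M)$, $H=\Aut(N)$. We extend the terms ``sibling'' and ``cell'' to $M$ and $N$. Every nested tree has an $L$-embedding into $N$.

By the extension property, each point of $M$ has points below it, and infinitely many black points and infinitely many white points above it. Also, between any two distinct siblings in $M$ lies a third.

\section{Minimal flows of \texorpdfstring{$\Aut(M)$}{Aut(M)}}\label{flows}

We can now prove the main result. The model-theoretic assertions refer to a relational presentation of $M$ with the same automorphism group, given in Section \ref{modeltheory}.

\begin{thm}\label{main}
The structure $M$ is homogeneous in a finite relational language, finitely bounded and NIP. There is a non-trivial metrisable minimal $G$-flow $X$ such that for every non-trivial minimal $G$-flow $Y$:
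\begin{enumerate}
\item $X$ is a generic factor of $Y$;
\item for each $a\in M$, all $G_a$-orbits on $Y$ are nowhere dense. In particular, all $G$-orbits on $Y$ are meagre.
\end{enumerate}
\end{thm}

\subsection{Preparatory definitions and lemmas}

\begin{defn}
Let $X$ be the set of maps $\xi:M\to M\cup\{\infty\}$ such that $\xi(x)\in\up x\cup\{\infty\}$ for all $x$, and such that \eqref{clause} holds with $\xi$ in place of $s$.
\end{defn}

Give $M\cup\{\infty\}$ the topology of the one-point compactification. Then $X$ is closed in $(M\cup\{\infty\})^M$. Its topology is generated by the conditions $\xi(x)=z$, for $x,z\in M$, and their negations. So $G$ acts continuously on $X$ by $(g\xi)(gx)=g(\xi(x))$. Informally, $\xi$ chooses an end in each cell, and $\xi(x)$ is the label of the branch at $x$ containing that end.

The definition of $X$ constrains each cell separately. For any $r<z$, one solution on the cell of $r$ is
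\begin{equation}\label{local}
\xi(r)=z,\qquad \xi(x)=e(x,r)\ \text{ for the siblings }x\neq r\text{ of }r.
\end{equation}

\begin{defn}
A \emph{request} in a nested tree, or in $M$ or $N$, is a finite set $\sigma$ of pairs $(x,z)$ with $x<z$, whose first coordinates lie in distinct cells. A map $\xi$ \emph{meets} $\sigma$ if $\xi(x)=z$ for all $(x,z)\in\sigma$. For a request $\sigma$ in $M$, let $[\sigma]$ be the set of $\xi\in X$ meeting $\sigma$.
\end{defn}

By \eqref{local}, each $[\sigma]$ is non-empty, and contains a point not taking the value $\infty$.

A point $v$ lies in or below the cell of $x$ iff $j(v,x)\sim x$, so this relation is preserved and reflected by embeddings. Call $(x,z)\in\sigma$ a \emph{lowest} pair if no point occurring in another pair of $\sigma$ lies in or below the cell of $x$. Every non-empty request has a lowest pair: take $x$ such that no other first coordinate lies below its cell.

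\begin{lem}\label{twin}
Let $K$ be $M$ or $N$. Let $x<z$ in $K$, with $z=s(x)$ if $K=N$. Let $E\sub K$ be a finite set with no point in or below the cell of $x$. Then there is $h\in\Aut(K)$, fixing $E\cup\{z\}$ pointwise, such that $x,hx$ are distinct siblings and $e(x,hx)=e(hx,x)=z$.
\end{lem}
\begin{proof}
The points not in or below the cell of $x$ form a set closed upwards and under $\sim$, and together with $x$ they form a substructure. So in the substructure $B$ generated by $E\cup\{x,z\}$, the point $x$ is minimal and has no other siblings.

Extend $B$ as follows. Insert two new points $t_0<t_1$ immediately above $x$. Enlarge the cell of $x$ to a path $x,u,x'$, where $x'$ is black iff $x$ is. Use the label $z$ at $x$ and at $x'$, and the labels $t_0,t_1$ at $u$. If $K=N$, make $u$ the root and let $s$ send all four new points to $z$.

The map sending $x$ to $x'$ and fixing $B\setminus\{x\}$ is an embedding of $B$ into this extension. Embed the extension in $K$ over $B$, and use homogeneity.
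\end{proof}

\begin{prop}\label{Xprop}
\leavevmode
\begin{enumerate}
\item Every non-empty open subset of $X$ contains some $[\sigma]$.
\item $X$ is minimal.
\item Let $a\in M$. Every non-empty open subset of $X$ meets two disjoint $G_a$-invariant open sets. In particular, $X$ is non-trivial.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $\xi\in X$, and let $B$ be a finite substructure of $M$. For each cell $D$ of $B$ we find $u<z$, with $u$ a sibling of the points of $D$, such that every $\eta\in X$ with $\eta(u)=z$ satisfies $\eta(x)=v\Leftrightarrow\xi(x)=v$ for all $x\in D$, $v\in B$. These pairs $(u,z)$ form the required request.

Suppose first that for some $r\in D$, the value $\xi(r)$ is not the label at $r$ of an edge of $D$. Take $u=r$. Take $z=\xi(r)$ if $\xi(r)\in B$, and otherwise take any $z>r$ outside $B$. By \eqref{clause}, $\eta(x)=e(x,r)=\xi(x)$ for all $x\in D\setminus\{r\}$.

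Otherwise, $\xi$ selects an edge of $D$ at each point of $D$. As $D$ has fewer edges than points, some edge $xy$ is selected at both ends. Take $u\in M$ strictly between $x$ and $y$, and take $z>u$ different from $e(u,x)$ and $e(u,y)$. By \eqref{clause}, $\eta(v)=e(v,u)=\xi(v)$ for all $v\in D$.

(2) By (1), it suffices to show that each $\xi\in X$ meets some translate of each request $\sigma$. We use induction on $|\sigma|$. Let $(x,z)$ be a lowest pair, and let $\sigma'=\sigma\setminus\{(x,z)\}$. After translating $\sigma$, we may assume that $\xi$ meets $\sigma'$. Take $h$ from Lemma \ref{twin}, where $E$ is the set of points occurring in $\sigma'$. By \eqref{clause}, $\xi(x)=z$ or $\xi(hx)=z$. So $\xi$ meets $\sigma$ or $h\sigma$.

(3) Let $U_n$ be the set of $\xi$ for which $\xi(a),\dots,\xi^n(a)$ lie in $M$ and $\xi^n(a)$ is black. Define $U_n'$ likewise with white. These sets are open, disjoint and $G_a$-invariant.

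Given $\sigma$, take $\xi\in[\sigma]$ not taking the value $\infty$. The points $a<\xi(a)<\xi^2(a)<\cdots$ lie in distinct cells, so for some $n$ the cell of $r=\xi^{n-1}(a)$ contains no first coordinate of $\sigma$. Using \eqref{local}, we can change $\xi$ on this cell alone so that $\xi(r)$ is any given point above $r$. Hence $[\sigma]$ meets both $U_n$ and $U'_n$.
\end{proof}

\subsection{Setup and notation}\label{setup}

Until the end of Section \ref{recover}, fix a nested tree $A$ and a non-trivial minimal subflow $Y\sub\Col(A)$.

A \emph{pattern} is a pair $(B,w)$, where $B\in\C$ and $w:\Emb(A,B)\to\{0,1\}$. It \emph{occurs} if there are $y\in Y$ and an embedding $g:B\to M$ with $w(f)=y(gf)$ for all $f$. By homogeneity, $g$ can be prescribed in advance.

Consider the $\{0,1\}$-colourings of the $L$-embeddings $A\to N$ whose restriction to each finite $L$-substructure of $N$ occurs. By compactness such colourings exist, and they form an $H$-flow. As $H$ is extremely amenable, this flow has a fixed point $\chi$.

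A \emph{realisation} of $(B,w)$ is an $L$-embedding $\varphi:B\to N$ with $\chi(\varphi f)=w(f)$ for all $f$. If $\varphi$ is a realisation, then so is $h\varphi$ for each $h\in H$.

A pattern occurs iff it has a realisation. One direction holds by the choice of $\chi$. For the other, suppose that $(B,w)$ occurs. Finitely many translates of the corresponding open set cover $Y$. So there is $B'\in\C$ such that every occurring pattern on $B'$ contains a copy of $(B,w)$, and we can embed $B'$ in $N$.

\begin{defn}
Let $\sigma$ be a request in $B$. The pattern $(B,w)$ \emph{excludes} $\sigma$ if there is no realisation $\varphi$ of $(B,w)$ such that $s$ meets $\varphi\sigma$. For $x<z$ in $B$, the pattern \emph{forces} $(x,z)$ if $s(\varphi x)=\varphi z$ for every realisation $\varphi$.
\end{defn}

\subsection{Overview of the proof}

We show that a generic $y\in Y$ determines a point of $X$, through the pairs forced by its finite restrictions.

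If occurring patterns placed no constraint on $s$, we could make many copies of a given $B$ look alike in $N$, and transfer one colour from each copy to the first. This would produce a constant colouring in $Y$. So some request is excluded (Lemma \ref{exclude}).

The disjunction \eqref{clause} is then used twice. It lets us remove pairs from an excluded request until only one remains (Lemma \ref{single}). It also turns the exclusion of one pair into the forcing of another (Lemma \ref{force}).

\subsection{Excluding a request}

\begin{lem}\label{exclude}
Some occurring pattern excludes some request.
\end{lem}
\begin{proof}
Suppose not. Let $B\in\C$ contain a copy of $A$, and let $f_1,\dots,f_n$ be all the embeddings $A\to B$. Form $C\in\C$ from $n$ disjoint copies $\iota_1(B),\dots,\iota_n(B)$ of $B$ by placing each below a minimal point of the next, and then adding a new top $z$. Each $\iota_i$ is an embedding which maps cells of $B$ onto cells of $C$.

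Choose a point in each cell of $A$. The sets $\iota_if_i(A)$ meet pairwise disjoint families of cells of $C$. So we can choose a point in each cell of $C$ in such a way that each $\iota_if_i$ extends to an embedding $A^+\to C^+$. Embed $C^+$ in $N$, and let $(C,w)$ be the pattern induced by $\chi$. As $N$ is homogeneous and $\chi$ is $H$-invariant, all the $w(\iota_if_i)$ have the same value $\varepsilon$.

Now let $R$ consist of one point from each cell of $B$, and let
\[\sigma=\{(\iota_ir,z):r\in R,\ 1\leq i\leq n\}.\]
By assumption, $(C,w)$ has a realisation $\varphi$ with $s(\varphi\iota_ir)=\varphi z$ for all $r\in R$ and all $i$. By \eqref{clause}, $s(\varphi\iota_ix)=\varphi\iota_i\,e(x,r)$ for every sibling $x\neq r$ of $r$ in $B$.

Let $Z=\{\varphi z,s(\varphi z),s^2(\varphi z),\dots\}$, a finite chain ending at the top of $N$. By Lemma \ref{rootedsub}, each $\varphi\iota_i(B)\cup Z$ is an $L^+$-substructure of $N$. The map $\varphi\iota_ix\mapsto\varphi\iota_1x$, extended by the identity on $Z$, is an isomorphism between two of these substructures, and so extends to an element of $H$. Therefore
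\[\chi(\varphi\iota_1f_i)=\chi(\varphi\iota_if_i)=\varepsilon\qquad(1\leq i\leq n).\]
So a constant pattern on $B$ occurs. As $B$ was arbitrary, compactness gives a constant colouring in $Y$. This is a fixed point, which is impossible since $Y$ is minimal and non-trivial.
\end{proof}

\begin{lem}\label{single}
Some occurring pattern excludes a request consisting of one pair.
\end{lem}
\begin{proof}
Among all occurring patterns $(B,w)$ and requests $\sigma$ excluded by them, choose one with $|\sigma|$ least. Occurring patterns have realisations, so $\sigma\neq\varnothing$. Suppose that $|\sigma|\geq2$. Let $(x,z)$ be a lowest pair, and put $\sigma'=\sigma\setminus\{(x,z)\}$.

By minimality, $\{(x,z)\}$ is not excluded. So we may identify $B$ with the image of a realisation and assume that $B\sub N$, $w=\chi|_B$ and $s(x)=z$. Take $h\in H$ from Lemma \ref{twin}, where $E$ is the set of points occurring in $\sigma'$. Let $B'$ be the $L$-substructure generated by $B\cup hB$.

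We claim that the occurring pattern $(B',\chi|_{B'})$ excludes $\sigma'$. Suppose that $\psi$ is a realisation of it such that $s$ meets $\psi\sigma'$. Both $\psi|_B$ and $\psi h|_B$ are realisations of $(B,w)$, and they agree on $E\cup\{z\}$. The points $\psi x,\psi hx$ are distinct siblings with $e(\psi x,\psi hx)=e(\psi hx,\psi x)=\psi z$. By \eqref{clause}, $s$ meets $\psi\sigma$ or $\psi h\sigma$, although $(B,w)$ excludes $\sigma$.

This proves the claim, which contradicts the minimality of $|\sigma|$.
\end{proof}

\subsection{Recovering a point of \texorpdfstring{$X$}{X}}\label{recover}

\begin{lem}\label{force}
Let $x\in N$ be a point other than the top. There is a finite $L$-substructure $B'$ of $N$, containing $x$ and $s(x)$, such that $(B',\chi|_{B'})$ forces $(x,s(x))$.
\end{lem}
\begin{proof}
By Lemma \ref{single}, there is a finite $L$-substructure $B$ of $N$ such that $(B,\chi|_B)$ excludes a request $\{(u,z)\}$. In particular, $s(u)\neq z$. Let $T$ be the $L^+$-substructure generated by $u,z$, and let $T'$ be the one generated by $x$. These are chains, with least points $u$ and $x$ respectively.

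Take a copy $v\mapsto\hat v$ of $T$, disjoint from $T'$, and identify the two tops. Insert the remaining points $\hat v$ with $v\neq u$, in order, between $x$ and $s(x)$. Make $\hat u$ a sibling of $x$, joined to it by an edge with label $s(x)$ at $x$ and label $\hat z$ at $\hat u$. Keep the values of $s$ from both chains. As $s(u)\neq z$, the point $\hat u$ is a root for the cell $\{x,\hat u\}$. So we obtain a member of $\D$ with both chains as substructures.

Embed this structure in $N$ over $T'$. By homogeneity there is $h\in H$ with $hv=\hat v$ for all $v\in T$. Thus $x,hu$ are distinct siblings, with
\[e(x,hu)=s(x),\qquad e(hu,x)=hz.\]
Let $B'$ be the $L$-substructure generated by $hB\cup\{x\}$, and let $\psi$ be a realisation of $(B',\chi|_{B'})$. Then $\psi h|_B$ realises $(B,\chi|_B)$, so $s(\psi hu)\neq\psi hz=e(\psi hu,\psi x)$. By \eqref{clause}, $s(\psi x)=e(\psi x,\psi hu)=\psi(s(x))$.
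\end{proof}

\begin{prop}\label{factor}
$X$ is a generic factor of $Y$.
\end{prop}
\begin{proof}
For $x<z$ in $M$, let $O_{x,z}$ be the set of $y\in Y$ such that $(B,y|_B)$ forces $(x,z)$ for some finite substructure $B$ of $M$. These sets are open, and $gO_{x,z}=O_{gx,gz}$ for $g\in G$. Forcing is preserved when $B$ is enlarged, and $(B,y|_B)$ always has a realisation. So $O_{x,z}\cap O_{x,z'}=\varnothing$ for $z\neq z'$.

We claim that $O_x=\bigcup_zO_{x,z}$ is dense. Consider the basic open set given by an occurring pattern $(B,w)$ with $B\sub M$. We may assume that $B$ contains $x$ and a point above $x$. Let $\varphi$ be a realisation. Then $\varphi x$ is not the top of $N$, so Lemma \ref{force} gives $B'\sub N$ such that $(B',\chi|_{B'})$ forces $(\varphi x,s(\varphi x))$. We may assume that $B'\supseteq\varphi B$.

By the extension property of $M$, there is an embedding $\theta:B'\to M$ such that $\theta\varphi$ is the identity on $B$. As $(B',\chi|_{B'})$ occurs, there is $y\in Y$ with $y(\theta f)=\chi(f)$ for all $f\in\Emb(A,B')$. This $y$ lies in the given open set and in $O_x$, proving the claim.

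So $Y_0=\bigcap_xO_x$ is an invariant dense $G_\delta$ set. For $y\in Y_0$, let $\Phi(y)(x)$ be the unique $z$ with $y\in O_{x,z}$. Given distinct siblings $x,x'$, take $B$ large enough that $(B,y|_B)$ forces the values at both. Applying \eqref{clause} in a realisation shows that \eqref{clause} holds for $\Phi(y)$ at $x,x'$. Thus $\Phi(y)\in X$.

The map $\Phi$ is equivariant, and each of its coordinates is locally constant. Its image is dense as $X$ is minimal.
\end{proof}

\subsection{Meagre orbits and other consequences}

\begin{proof}[Proof of Theorem \ref{main}(1) and (2)]
The flow $X$ is metrisable, and it is minimal and non-trivial by Proposition \ref{Xprop}. Let $Y$ be any non-trivial minimal $G$-flow. Lemma \ref{subshift}, Proposition \ref{factor} and Lemma \ref{generic} give (1). Let $\Phi:Y_0\to X$ be the resulting map.

For open $U\sub X$, let $U^*$ be the largest open subset of $Y$ with $U^*\cap Y_0=\Phi^{-1}(U)$. The operation $U\mapsto U^*$ commutes with $G$. It takes non-empty sets to non-empty sets, and disjoint sets to disjoint sets.

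Suppose that some $G_a$-orbit is dense in a non-empty open set $W\sub Y$. By Lemma \ref{generic}, $\Phi(W\cap Y_0)$ is somewhere dense. So by Proposition \ref{Xprop}(3), it meets two disjoint $G_a$-invariant open sets $U,U'$. Then $W$ meets both $U^*$ and $(U')^*$, and hence so does the orbit. This is impossible, as these sets are disjoint and $G_a$-invariant.

Finally, $G_a$ has countable index in $G$. So each $G$-orbit is a countable union of nowhere dense sets.
\end{proof}

\begin{cor}\label{consequences}
\leavevmode
\begin{enumerate}
\item $G$ has no proper closed presyndetic subgroup.
\item No non-trivial minimal $G$-flow has an invariant probability measure.
\item No two non-trivial minimal $G$-flows are disjoint.
\item Every extremely amenable subgroup of $G$ has infinitely many orbits on $M^2$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) Let $\Gamma$ be closed and presyndetic, and let $A$ be a finite substructure of $M$. Let $c\in\Col(A)$ be the indicator function of the $\Gamma$-orbit of the inclusion $A\to M$, and put $Y=\overline{Gc}$. As $\Gamma$ fixes $c$, for each open subgroup $V$ finitely many translates of $\overline{Vc}$ cover $Y$.

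Every neighbourhood of $c$ contains such a set $\overline{Vc}$. So $c$ lies in every subflow of $Y$, and $Y$ is minimal. Taking $V=G_a$ shows that $G_ac$ is somewhere dense, so $Y$ is trivial by Theorem \ref{main}(2). Thus $c$ is constant, and $\Gamma$ is transitive on $\Emb(A,M)$. As $A$ was arbitrary, $\Gamma$ is dense, so $\Gamma=G$.

(2) Let $Y$ be minimal and non-trivial. For $x<z$ put $W_{x,z}=[\{(x,z)\}]^*\sub Y$. Fix $x$, and let $z$ range over the black points above $x$. This gives infinitely many pairwise disjoint non-empty open sets, permuted transitively by $G_x$. By minimality, an invariant probability measure would give them all the same positive measure, which is impossible.

(3) Let $Y,Y'$ be minimal and non-trivial, and define $W_{x,z}\sub Y$, $W'_{x,z}\sub Y'$ as in (2). The union of the sets $W_{x,z}\times W'_{x,z'}$ with $z\neq z'$ is non-empty, open and invariant. If $Y\times Y'$ were minimal, finitely many of these sets would cover it. Let $S$ be the finite set of points $x$ involved.

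Take $\xi\in X$ not taking the value $\infty$. The points of $X$ agreeing with $\xi$ on $S$ form a non-empty open set. So there are $y\in\bigcap_{x\in S}W_{x,\xi(x)}$ and $y'\in\bigcap_{x\in S}W'_{x,\xi(x)}$. The pair $(y,y')$ is not covered, a contradiction.

(4) An extremely amenable subgroup fixes some $\xi\in X$. By Lemma \ref{twin} and \eqref{clause}, every $z\in M$ is a value of $\xi$. So, fixing $z$, for each $n$ there is $x_n$ with $\xi^n(x_n)=z$. As $\xi$ moves points strictly upwards, the pairs $(x_n,z)$ lie in distinct orbits.
\end{proof}

\subsection{\texorpdfstring{$M$}{M} is finitely homogeneous and NIP}\label{modeltheory}

We finish with the remaining assertions of Theorem \ref{main}. By Lemma \ref{closure}, $G$ has finitely many orbits on each $M^n$. Let $L'$ be the finite relational language with one symbol for each $G$-orbit on $M^{48}$.

\begin{prop}
As an $L'$-structure, $M$ is homogeneous and has automorphism group $G$. Moreover, $M$ is finitely bounded and NIP.
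\end{prop}
\begin{proof}
Let $f$ be an $L'$-isomorphism between finite subsets of $M$. Equality, the relations of $L$ and the graphs of its functions all have arity at most $4$, and $\tau$ has $12$ variables. So by Lemma \ref{closure}, $\tau(\bar x)\mapsto\tau(f\bar x)$ is a well-defined isomorphism between the generated $L$-substructures, and it extends $f$. Hence $f$ extends to an element of $G$. This gives homogeneity, and shows that the automorphism group is $G$.

For finite boundedness, let $S$ be a finite $L'$-structure all of whose substructures with at most $72$ points embed in $M$. We show that $S$ embeds in $M$. For $\bar x,\bar y\in S^{12}$, write $\bar x\approx\bar y$ if $\tau(\bar x)=\tau(\bar y)$ after embedding their entries in $M$. By homogeneity this does not depend on the embedding.

Define the relations and functions of $L$ on $S^{12}/{\approx}$ in the same way. By Lemma \ref{closure}, each value of a function is represented by a tuple drawn from the entries of its arguments. Checking that these definitions are consistent involves at most $72$ points of $S$ at a time. For $S_0\sub S$ with $|S_0|\leq48$, the set $S_0^{12}/{\approx}$ is a substructure, isomorphic to the one generated by a copy of $S_0$ in $M$. So $S^{12}/{\approx}$ satisfies the axioms of Lemma \ref{axioms}, and therefore embeds in $M$. Composing with $x\mapsto(x,\dots,x)$ gives an $L'$-embedding of $S$.

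For NIP, note that a nested tree on $k$ given points is determined by the following data for each point: whether it is black, the point immediately above it, its neighbour towards a chosen point of its cell, and the two labels of the edge to that neighbour. So there are at most $(2k^4)^k$ such trees. By Lemma \ref{closure}, $G$ has $2^{O(n\log n)}$ orbits on $M^n$. A formula in $d$ variables with the independence property would give at least $2^{n^2}$ orbits on $M^{dn}$ for every $n$, so there is no such formula.
\end{proof}

This completes the proof of Theorem \ref{main}.

\end{document}
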